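\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{que}[prop]{Question}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Qb{\overline{\mathbb{Q}}}
\def\M{\mathcal{M}}
\def\PCF{\mathcal{P}}
\def\V{\mathcal{V}}
\def\D{\mathcal{D}}
\def\ve{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Van}{Van}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Multiplicative Relations and Plane Curves]{Multiplicative Relations, Plane Curves, and Postcritically Finite Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
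A complex number $c$ is \emph{postcritically finite} if $0$ has finite orbit under $z^2+c$.
We prove that an irreducible plane curve of degree $\delta$, other than a horizontal line, a vertical line, or the diagonal, has at most $C\delta^{12}$ points with postcritically finite coordinates, where $C$ is an effectively computable absolute constant.
This makes the dynamical Andr\'e--Oort theorem for pairs of quadratic polynomials effective, with a polynomial bound.
We deduce that Galois orbits of pairs are equidistributed with a power saving and that, for each $n$, only finitely many $n$-tuples of distinct postcritically finite parameters satisfy a multiplicative relation with non-zero exponents.
The proof uses two consecutive Laurent coefficients of $\log\Psi'$, where $\Psi$ uniformizes the exterior of the Mandelbrot set.
\end{abstract}
\maketitle

\section{Introduction}

Let $\PCF$ denote the set of $c\in\C$ for which $0$ has finite orbit under $f_c(z)=z^2+c$.
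These \emph{postcritically finite} parameters are algebraic integers, and since the work of Baker and DeMarco \cite{BD} they have been regarded as dynamical counterparts of singular moduli.
They satisfy some multiplicative relations.  For instance, the roots of $c^3+2c^2+c+1$ belong to $\PCF$ and have product $-1$, and the roots of $c^3+2c^2+2c+2$ belong to $\PCF$ and have product $-2$, which is itself in $\PCF$.
Pila and Tsimerman \cite{PT} showed that for each $n$ there are only finitely many minimal multiplicatively dependent $n$-tuples of distinct singular moduli.  Our first result is an effective analogue for $\PCF$:

\begin{thm}
\label{mult}
Let $c_1,\ldots,c_n$ be distinct non-zero elements of $\PCF$.  If $c_1^{k_1}\cdots c_n^{k_n}\in\Q$ for some non-zero integers $k_i$, then
$$[\Q(c_1,\ldots,c_n):\Q]\le C^n(n!)^{25},$$
where $C$ is an effectively computable absolute constant.  In particular, for each $n$ there are only finitely many such $n$-tuples.
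\end{thm}

Call an irreducible curve in $\C^2$ \emph{special} if it is a horizontal line, a vertical line, or the diagonal $x=y$.
We deduce Theorem~\ref{mult} from the main theorem of the paper:

\begin{thm}
\label{main}
An irreducible, non-special algebraic curve of degree $\delta$ in $\C^2$ contains at most $C\delta^{12}$ points of $\PCF\times\PCF$, where $C$ is an effectively computable absolute constant.
\end{thm}

That such a curve has only finitely many points in $\PCF\times\PCF$ is a theorem of Ghioca, Krieger, Nguyen, and Ye \cite{GKNY}.  It is a case of the dynamical Andr\'e--Oort conjecture, which has since been proved for much more general one-parameter families (see \cite{FG,JX}).
DeMarco and Mavraki \cite{DM} extended the theorem of \cite{GKNY} to subvarieties of $\C^n$ and deduced that the number of points is bounded in terms of $\delta$ alone.
Their argument does not estimate the bound, and to our knowledge no estimate for its growth has been given.
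Polynomial bounds have long been known for torsion points and small points on tori (see, e.g., \cite{DP}), but their proofs use the endomorphisms of the torus, for which there is no substitute in parameter space.
Since $\PCF\times\PCF$ is Zariski-dense, there are smooth curves of degree $\delta$ through $\delta(\delta+3)/2$ of its points.  The best exponent in Theorem~\ref{main} is therefore between $2$ and $12$; we have not tried to optimize it.

We prove somewhat more.  Theorem~\ref{bogomolov} gives the same bound for the points whose canonical height is at most a small multiple of $\delta^{-10}$.  Theorem~\ref{equi} says that the conjugates of any two distinct elements of $\PCF$ of degree at least $N$ are distributed independently, up to an error $O(N^{-1/25})$.  For a single parameter, equidistribution with a power saving is due to Favre and Rivera-Letelier \cite{FRL}.
For pairs, independence without a rate follows from \cite{GKNY} and Yuan's theorem \cite{Yuan}, and this would suffice for the bare finiteness statement in Theorem~\ref{mult}.  We use neither of these two results.

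The proof has an arithmetic part and an analytic part.  The Mandelbrot set $\M$ has capacity $1$ and contains all conjugates of every element of $\PCF$.  This forces a curve with many points in $\PCF\times\PCF$ to be very close, outside $\M\times\M$, to a union of curves
$$x=\Psi(w),\qquad y=\Psi(e^{i\beta}w^\alpha),$$
where $\Psi$ is the conformal map from $|w|>1$ onto $\C\setminus\M$.  An exact relation of this kind is also the starting point of \cite{GKNY}, where it is excluded by the combinatorics of external rays; see also \cite{Luo}.  We need an obstruction which survives small errors.  Write $\log\Psi'(w)=\sum\lambda_nw^{-n}$.  As $dy/dx$ is a function of degree $O(\delta^2)$ on the curve, $\log|dy/dx|$ cannot oscillate much at frequencies far above $\delta^2$, so $\lambda_n$ must be close to $e^{-i\beta n/\alpha}\lambda_{n/\alpha}$ at such frequencies.  On the other hand, we show that $\lambda_{2^k-1}$ is close to $1/2$ and $\lambda_{2^k}$ is close to $-1/4$ for a set of $k$ with bounded gaps.  Since these indices are consecutive, $\alpha=1$ and $e^{i\beta}$ is near $1$.  The curve is then so close to the diagonal that, by the product formula, it is the diagonal.

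In \S2, we fix notation for potentials and heights.
In \S3, we study the coefficients $\lambda_n$.
Lower bounds for the height of a curve are proved in \S4, when it has a horizontal or vertical asymptote, and in \S5, when it does not.
Theorem~\ref{main} is proved in \S6 and the equidistribution theorem in \S7.
The proof of Theorem~\ref{mult} is in \S8, with some other consequences and some questions.

\section{Potentials and Heights}

All constants in this paper, including those implied by $O$, $\ll$, and $\gg$, are effectively computable.  Implied constants are absolute unless a subscript says otherwise.  We regard $\Qb$ as a subfield of $\C$.  Norms of functions on a circle are taken with respect to arc length, normalized to have mass $1$.

Define monic polynomials $\xi_k\in\Z[c]$ of degree $2^k$ by
$$\xi_0=c,\qquad \xi_{k+1}=\xi_k^2+c.$$
The Mandelbrot set $\M$ is the set on which the sequence $\xi_k$ is bounded or, equivalently, bounded by $2$.  It contains the interval $[-2,0]$ and the roots of every $\xi_k$.  The set $\PCF$ consists of the roots of the polynomials $\xi_j-\xi_k$, $j>k$, so it is a Galois-stable set of algebraic integers contained in $\M$.  Let
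$$G(c)=\lim_{k\to\infty}2^{-k}\log^+|\xi_k(c)|.$$
By a theorem of Douady and Hubbard \cite{DH} (see also \cite[Ch.~VIII]{CG}), there is a conformal isomorphism $\Psi(w)=w+O(1)$ from $\{|w|>1\}$ onto $\C\setminus\M$, and $G(\Psi(w))=\log|w|$.  The image of normalized arc length under the radial limits of $\Psi$ is the equilibrium measure $\mu$ of $\M$.  Its support is $\partial\M$, and
$$\int\log|c-c'|\,d\mu(c')=G(c)$$
for all $c\in\C$.  We set
$$\Lambda(w)=\log\Psi'(w)=\sum_{n=1}^\infty\lambda_nw^{-n},$$
and we agree that $\lambda_t=0$ if $t$ is not an integer.

\begin{lem}
\label{Green}
For all $k\ge0$, we have
$$\log^+|\xi_k|-\log2\le 2^kG\le\log^+|\xi_k|+\log 3.$$
Moreover, $G(-2-t)\ge\sqrt t/5$ for $0<t\le1$.
\end{lem}

\begin{proof}
The lower bound for $2^kG$ is the maximum principle for $\xi_k(\Psi(w))/w^{2^k}$.  If $|c|>2$, then $|\xi_k|\ge|c|$ for all $k$.  Thus $X_k=\max(2,|\xi_k|)$ is always at least $|c|$, so $\frac32X_{k+1}\le(\frac32X_k)^2$.  This gives $2^kG\le\log\frac32X_k$ and hence the upper bound.

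For $c=-2-t$, write $|\xi_k|=2+t_k$.  Then $t_0=t$ and $t_{k+1}\ge4t_k-t$, so $t_k\ge\frac23\cdot 4^kt$.  If $k$ is minimal with $4^kt\ge6$, then $2^kG(c)\ge\log3>1$ and $2^k<5/\sqrt t$.
\end{proof}

\begin{lem}
\label{Univalent}
The following statements hold.
\begin{itemize}
\item[(i)] $|\Lambda(w)|\le-\log(1-|w|^{-2})$ and $|\Lambda'(w)|\le4/(|w|-1)$.
\item[(ii)] If $Q$ is a polynomial and $Q(\Psi(w))=\sum_{n\in\Z}a_nw^{-n}$, then
$$\sum_{n>0}n|a_n|^2\le\sum_{n<0}|n||a_n|^2.$$
\item[(iii)] $G(c)^2\le\dist(c,\M)$.
\end{itemize}
\end{lem}

\begin{proof}
The bounds in (i) are Goluzin's inequality and Bieberbach's inequality, the latter applied in the disk of radius $|w|-1$ around $w$; see \cite[Chs.~2, 4]{Duren}.  Part (ii) is the area theorem: the integral of $|Q'|^2$ over $\{G\le s\}$ is $-\pi\sum n|a_n|^2e^{-2ns}$, and we let $s\to0$.  By (i), outside $\M$ we have $|\nabla G|=|w\Psi'(w)|^{-1}\le(2\sinh G)^{-1}$.  Thus $|\nabla(G^2)|\le1$, which gives (iii).
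\end{proof}

We normalize the Laplacian so that $\Delta\log|z|$ has mass $1$ at $0$.  Let $\D$ denote the space of continuous real functions on the Riemann sphere whose Laplacian is a finite signed measure, and let
$$\langle u,v\rangle=-\int u\,\Delta v.$$
On smooth functions this is $1/2\pi$ times the Dirichlet form.  Smoothing by convolution over the rotation group, we see that it is symmetric and positive semidefinite on all of $\D$, so the Cauchy--Schwarz inequality applies.

\begin{defn}
For non-zero $Q\in\C[x]$ and $P\in\C[x,y]$, we set
$$m(Q)=\int\log|Q|\,d\mu,\qquad m(P)=\iint\log|P|\,d\mu\,d\mu.$$
\end{defn}

If $Q$ has leading coefficient $a$ and roots $r_i$, then
\begin{equation}
\label{Jensen}
m(Q)=\log|a|+\sum_iG(r_i).
\end{equation}
The function $G(c)-\log^+|c|$ extends continuously to the sphere.  Comparing with the classical Mahler measure \cite[\S1.6]{BG}, one variable at a time, we see that $m(Q)$ is continuous on non-zero polynomials of bounded degree and that
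\begin{equation}
\label{Length}
m(P)=\log\|P\|+O(\delta)
\end{equation}
if $P$ has degree at most $\delta$ in each variable.  Here $\|P\|$ is the sum of the absolute values of the coefficients.

Let $K$ be a number field.  For each place $v$, let $|\cdot|_v$ extend a standard absolute value of $\Q$, and let $n_v=[K_v:\Q_v]/[K:\Q]$.  The archimedean $n_v$ sum to $1$, and $\sum_vn_v\log|a|_v=0$ for $a\in K^\times$.  For a non-zero polynomial $P$ over $K$ in one or two variables, let $m_v(P)=m(\sigma P)$ if $v$ comes from $\sigma\colon K\to\C$.  If $v$ is finite, let $m_v(P)$ be the maximum of $\log|a|_v$ over the coefficients $a$ of $P$.

\begin{defn}
The \emph{height} of $P$ is $h(P)=\sum_vn_vm_v(P)$.  The \emph{canonical height} of $a\in\Qb$ is $\hat h(a)=h(x-a)$.
\end{defn}

These quantities do not depend on $K$.  They are non-negative by \eqref{Jensen} and the product formula, and $\hat h$ vanishes on $\PCF$.

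\section{Coefficients of the Exterior Map}

In this section, we write $z=1/w$ and regard $c=\Psi(1/z)$, and every polynomial in $c$, as a function of $z$ in the unit disk.  The $z^n$ coefficient of a series $F$ is denoted $[z^n]F$.  The functions
$$u_j=z^{2^j}\xi_j$$
are holomorphic, zero-free, and bounded by $2$, with $u_j(0)=1$.  Let $v_j=\log u_j$, with $v_j(0)=0$.  As $\re v_j\le\log2$, Carath\'eodory's inequality shows that all coefficients of $v_j$ have absolute value at most $2\log 2$.

Let $g(Z)\in1+Z\,\Q[c][[Z]]$ be the unique solution of
$$g(Z)^2=g(Z^2)-cZ.$$
This is a form of B\"ottcher's equation; the coefficients of $g$ are the Mandelbrot polynomials of \cite[\S6]{Larsen}, evaluated at $-c/2$.  We write
$$\log g(Z)=\sum_{r=1}^\infty\ell_r(c)Z^r.$$
By induction, the $Z^r$ coefficient of $g$ has degree at most $r$ in $c$, and so $\deg\ell_r\le r$.
The first assertion of the next lemma is well known (cf.\ \cite{ES}).

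\begin{lem}
\label{Formal}
For all $i,j\ge0$, we have $v_j=O(z^{2^{j+1}-1})$,
$$v_j=\sum_{r=1}^\infty\ell_r(c)z^{r2^{j+1}},\qquad\text{and}\qquad\ell_{2^i}=-2^{-i-1}\xi_i.$$
\end{lem}

\begin{proof}
We have $u_j^2=u_{j+1}-cz^{2^{j+1}}$, and $c$ has a simple pole at $z=0$.  Thus $v_{j+i}\equiv2^iv_j$ modulo $z^{2^{j+1}-1}$ for all $i$.  As the coefficients of $v_{j+i}$ are bounded, the first claim follows.

The power series $\tilde u_j=g(z^{2^{j+1}})$ satisfy the same recurrence as the $u_j$ and are also $1+O(z^{2^{j+1}-1})$.  Since $(u_j-\tilde u_j)(u_j+\tilde u_j)=u_{j+1}-\tilde u_{j+1}$, the order of vanishing of $u_j-\tilde u_j$ does not depend on $j$.  It is therefore infinite, which is the second claim.

For the third, let $\psi(W)=Wg(W^{-2})$, so that $f_c(\psi(W))=\psi(W^2)$, and let $N=2^{i+1}$.  As $\zeta$ ranges over the $N$th roots of unity, the series $\psi(\zeta W)$ are the $N$ roots $X$ of $f_c^{i+1}(X)=\psi(W^N)$.  Their product is $\xi_i-\psi(W^N)$, while the product of the $\zeta W$ is $-W^N$.  Hence
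$$\prod_\zeta g(\zeta^{-2}W^{-2})=1-\xi_iW^{-N}+O(W^{-2N}).$$
Taking logarithms and comparing $W^{-N}$ coefficients, we get $N\ell_{N/2}=-\xi_i$.
\end{proof}

In particular, $V=\sum_{j\ge0}v_j$ converges locally uniformly in the disk, and
\begin{equation}
\label{Faber}
\xi_0=z^{-1}-\tfrac12+O(z),\qquad \xi_i=z^{-2^i}+O(z)\quad(i\ge1).
\end{equation}

\begin{lem}
\label{Small}
There is a constant $\kappa>0$ such that for $j\ge0$ and $0<t\le1$,
$$\int\log^+\frac t{|\xi_j|}\,d\mu\ll t^\kappa.$$
\end{lem}

\begin{proof}
The integrand is $\log\max(|\xi_j|,t)-\log|\xi_j|$, and $m(\xi_j)=0$.  The integral is therefore the mean of $m(\xi_j-\zeta)$ over $|\zeta|=t$.  By \eqref{Jensen}, it is enough to show that $|\xi_j(c)|=t$ implies $2^jG(c)\ll t^\kappa$.

For such $c$ we have $|c|\le2$, so $\log(1+|f_c(\zeta)|)=2\log(1+|\zeta|)+O(1)$.  The limit $G_c(\zeta)$ of $2^{-n}\log(1+|f_c^n(\zeta)|)$ thus differs from the $n$th term by $O(2^{-n})$.  Also, $f_c$ expands the metric $|d\zeta|/(1+|\zeta|)$ by at most an absolute constant $L\ge2$.  Hence
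$$G_c(\zeta)-G_c(0)\ll2^{-n}(1+L^n|\zeta|)$$
for all $n\ge0$.  For $|\zeta|=t$ and suitable $n$, this is $O(t^\kappa)$ with $\kappa=\log2/\log L$.  Finally, $G_c(\xi_j)-G_c(0)=(2^j-\frac12)G(c)$.
\end{proof}

For a power series $F$, let $B_iF$ be the sum of its terms of degree $n$ with $2^i\le n<2^{i+1}$.  Note that $B_iv_j=0$ for $i<j$.

\begin{lem}
\label{Blocks}
There is a constant $\kappa'>0$ such that, on the unit circle,
$$\|B_{j+l}v_j\|_6\ll2^{-\kappa'l}\qquad\text{and}\qquad\|v_0+\cdots+v_{k-1}\|_6\ll\sqrt k$$
for all $j,l\ge0$ and $k\ge1$.
\end{lem}

\begin{proof}
The mean of $\log|u_j|=\log|\xi_j|$ on the unit circle is $m(\xi_j)=0$, so $u_j$ is an outer function.  The Taylor coefficients of $v_j$ are thus twice the Fourier coefficients of $\log|\xi_j|$ of positive index.  Lemma~\ref{Small} gives $\mu\{|\xi_j|<t\}\ll t^\kappa$.  As $|\xi_j|\le2$ on the circle, it follows that
$$\bigl\|\log|\xi_j|\bigr\|_{12}\ll1,\qquad\bigl\|\log^+(t/|\xi_j|)\bigr\|_2\ll t^{\kappa/2}.$$
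By M.~Riesz's theorem \cite[Ch.~VII]{Zygmund}, $v_j$ belongs to the Hardy space $H^{12}$, and $\|B_iv_j\|_{12}\ll1$.

Let $R$ denote rotation by the angle $2^{-j-l}$.  By \eqref{Faber} and Lemma~\ref{Univalent}(ii), the Fourier coefficients $a_n$ of $\xi_j$ satisfy $\sum|n||a_n|^2\le2^{j+1}$.  As $|e^{i\theta}-1|^2\le2|\theta|$, we get $\|R\xi_j-\xi_j\|_2\ll2^{-l/2}$.  The function $\log\max(|\cdot|,t)$ has Lipschitz constant $1/t$, so
$$\bigl\|R\log|\xi_j|-\log|\xi_j|\bigr\|_2\ll t^{-1}2^{-l/2}+t^{\kappa/2}.$$
On the frequencies selected by $B_{j+l}$, the operator $R-1$ is bounded below.  Taking $t=2^{-l/4}$, we obtain $\|B_{j+l}v_j\|_2\ll2^{-\kappa l/8}$, and the first claim follows by H\"older's inequality.

By the Littlewood--Paley inequality \cite[Ch.~XV]{Zygmund}, any polynomial $F$ without constant term satisfies
$$\|F\|_6\ll\Bigl\|\Bigl(\sum_i|B_iF|^2\Bigr)^{1/2}\Bigr\|_6\le\Bigl(\sum_i\|B_iF\|_6^2\Bigr)^{1/2}.$$
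We apply this to $F=\sum_{j<k}B_{j+l}v_j$ and sum over $l$.
\end{proof}

\begin{prop}
\label{VCoeff}
As $k\to\infty$, we have $[z^{2^k-1}]V\to-\frac12$ and $[z^{2^k}]V\to\frac14$, at a computable rate.
\end{prop}

\begin{proof}
Let $n=2^k-b$, where $b\in\{0,1\}$ and $k\ge1$.  Only the $v_j$ with $j=k-i-1$, $0\le i<k$, contribute to $[z^n]V$, and $[z^n]v_{k-i-1}\ll2^{-\kappa'i}$ by Lemma~\ref{Blocks}.  We may therefore fix $i$ and let $k\to\infty$.  By Lemma~\ref{Formal},
$$[z^n]v_{k-i-1}=\sum_{r=1}^\infty[z^{n-r2^{k-i}}]\,\ell_r(c).$$
As $\deg\ell_r\le r$, the terms with $r>2^i$ vanish once $2^{k-i}>2^i+1$.  The terms with $r<2^i$ are $O_i(2^{-k/2})$ by Lemma~\ref{Univalent}(ii).  The remaining term is $-2^{-i-1}[z^{-b}]\xi_i$.  By \eqref{Faber}, it vanishes for $i\ge1$, and for $i=0$ it is $-\frac12$ if $b=1$ and $\frac14$ if $b=0$.
\end{proof}

To pass from $V$ to $\Lambda$, we need the transversality sum
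$$T=\sum_{k=0}^\infty\frac1{2^k\xi_0\cdots\xi_{k-1}}=\sum_{k=0}^\infty\frac{z^{2^k-1}}{2^ku_0\cdots u_{k-1}},$$
which is holomorphic in the disk, with $T(0)=1$.  This sum is a standard tool for comparing parameter space with the dynamical plane \cite{Levin}, and its boundary behavior with respect to $\mu$ has been studied by Graczyk and \'Swi\c{a}tek \cite{GS}.  We prove what we need directly.

\begin{lem}
\label{Nevanlinna}
We have $\Psi'\,T\,e^V=1$.  Moreover, $T=F_1/F_2$, where $F_1$ and $F_2$ are holomorphic, zero-free, and bounded by $1$ in the disk, and $|F_i(0)|\gg1$.
\end{lem}

\begin{proof}
Let $T_n$ be the sum of the terms of $T$ with $k\le n$.  By induction,
$$\frac{d\xi_n}{dc}=2^n\xi_0\cdots\xi_{n-1}T_n=2^nw^{2^n-1}u_0\cdots u_{n-1}T_n.$$
Since $u_n\to1$ locally uniformly, $d\xi_n/dw=2^nw^{2^n-1}(1+o(1))$.  The identity follows on letting $n\to\infty$.  In particular, $T$ has no zeros.

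Let $S_k=|v_0+\cdots+v_{k-1}|$.  As $|T|\le\sum2^{-k}e^{S_k}$ and $\sqrt e<2$,
$$\log^+|T|\le O(1)+\sum_{k=1}^\infty\max(S_k-k/2,0)\le O(1)+\sum_{k=1}^\infty(2/k)^5S_k^6.$$
By Lemma~\ref{Blocks}, the mean of the right hand side on any circle $|z|=r<1$ is $O(1)$.  Thus $\log^+|T|$ has a harmonic majorant $\re H$, with $H$ holomorphic and $\re H(0)\ll1$.  We take $F_2=e^{-H}$ and $F_1=TF_2$.
\end{proof}

\begin{prop}
\label{Consecutive}
For every $X\ge1$, there is an integer $n$ with $X\le n\ll X$ such that $|\lambda_n|\ge\frac15$ and $|\lambda_{n+1}|\ge\frac15$.
\end{prop}

\begin{proof}
We have $\Lambda=-V-\log T$.  For $k\ge1$ and $F$ holomorphic in the disk, let $\partial_kF$ denote the restriction of $2^{-k}\,dF/dz$ to the circle $|z|=1-2^{-k}$.  By Lemma~\ref{Univalent}(i), $\partial_k\Lambda\ll1$.  By Lemma~\ref{Blocks}, $\|B_iV\|_2\ll1$ for all $i$, so $\|\partial_kV\|_2\ll1$ by Parseval's identity.  Therefore $\|\partial_k\log T\|_2\ll1$.

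Parseval's identity also gives $\sum_k\|\partial_kF_i\|_2^2\ll1$.  Among any $J\ge2$ consecutive positive integers there is thus some $k$ for which $\|\partial_kF_i\|_2\ll J^{-1/2}$ for $i=1,2$.  The non-negative function $-\log|F_i|$ has mean $O(1)$ on the corresponding circle, so $|F_1|,|F_2|\ge J^{-1/4}$ outside a subset of measure $O(1/\log J)$.  Using the Cauchy--Schwarz inequality on this subset, we get
$$\|\partial_k\log T\|_1\ll J^{-1/4}+(\log J)^{-1/2}.$$
By Cauchy's formula, the $z^{2^k-1}$ and $z^{2^k}$ coefficients of $\log T$ satisfy the same bound.  We fix $J$ so that they are at most $1/40$ in absolute value.  If $k$ is larger than a suitable constant, Proposition~\ref{VCoeff} now shows that $\lambda_{2^k-1}$ and $\lambda_{2^k}$ are within $1/20$ of $\frac12$ and $-\frac14$ respectively.  We take $n=2^k-1$ for the first such $k$ with $2^k-1\ge X$.
\end{proof}

\section{Reduction to the Monic Case}

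In this section and the next, $P(x,y)$ is a polynomial which is irreducible over $\C$ and whose degree in each variable lies in $[1,\delta]$.  We write $d=\deg_yP$.  Let $p(x)$ be the leading coefficient of $P$ as a polynomial in $y$, and let $q(y)$ be its leading coefficient as a polynomial in $x$.

\begin{defn}
We say $P$ is \emph{monic} if $p$ and $q$ are both constant.
\end{defn}

We do not require the constants to be $1$.  The following lemma would be false if $\M$ were a disk.

\begin{lem}
\label{Tip}
If $Q\in\C[y]$ has degree $l\ge1$ and leading coefficient $a$, then
$$\max_\M\log|Q|-\log|a|\gg1/l.$$
\end{lem}

\begin{proof}
We may assume that $\max_\M|Q|=1$.  Then $\phi(z)=z^lQ(\Psi(1/z))$ is bounded by $1$ in the disk, and $\phi(0)=a$.  By the Schwarz--Pick lemma,
$$1-|\phi(z)|\le\frac{1+|z|}{1-|z|}(1-|a|).$$
Let $t=(10l)^{-2}$, and choose $z$ with $\Psi(1/z)=-2-t$.  By Lemma~\ref{Green}, $|z|\le e^{-1/(50l)}$.  As $|Q|\le1$ on $[-2,0]$, Chebyshev's inequality gives
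$$|Q(-2-t)|\le\cosh\bigl(l\cosh^{-1}(1+t)\bigr)\le e^{l^2t}=e^{1/100}.$$
Thus $|\phi(z)|\le e^{-1/100}$, and so $-\log|a|\ge1-|a|\gg1/l$.
\end{proof}

Suppose that $q$ has degree $l\ge1$, leading coefficient $a$, and roots $r_1,\ldots,r_l$.  Then $l\le d$.  The resultant of $q$ and $P$ with respect to $y$ is
$$R(x)=a^d\prod_{i=1}^lP(x,r_i),$$
and it is non-zero since $P$ is irreducible and involves $x$.  We define
$$A(P)=2d\,m(P)-(d-l)\,m(p)-m(R).$$

\begin{lem}
\label{Energy}
If $P\in\C[x,y]$ and $l\ge1$, then $A(P)\ge0$, and
$$m(P)-\log|a|+\sqrt{A(P)\log2\delta}\gg1/\delta.$$
\end{lem}

\begin{proof}
The function $U(y)=m(P(\cdot,y))$ is continuous and subharmonic, and $U(y)=d\log|y|+m(p)+o(1)$ at infinity.  By \eqref{Jensen}, $U\ge\log|q|$; in particular, $m(P)\ge\log|a|$.  Let $\nu$ be the measure of mass $d$ obtained by integrating the zero divisor of $P(x,\cdot)$ against $d\mu(x)$.  Factoring $P$ as a polynomial in $y$, we find
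$$U(y)=m(p)+\int\log|y-y'|\,d\nu(y'),\qquad\int G\,d\nu=m(P)-m(p).$$
Thus $u=U-d\cdot G-m(p)$ belongs to $\D$ and has Laplacian $\nu-d\cdot\mu$.  We have $\int u\,d\mu=m(P)-m(p)$ and
$$\int U\,d\nu\ge\int\log|q|\,d\nu=d\log|a|+\sum_i\bigl(U(r_i)-m(p)\bigr)=m(R)-l\,m(p).$$
Therefore,
$$0\le\langle u,u\rangle=2d\,\bigl(m(P)-m(p)\bigr)+d\,m(p)-\int U\,d\nu\le A(P).$$

Let $y_0\in\M$ and $0<r\le\frac12$, and let $\sigma$ be normalized arc length on the circle $|y-y_0|=r$.  By Lemma~\ref{Univalent}(iii), $\int G\,d\sigma\le\sqrt r$.  The function $\chi=\log\max(|y-y_0|,r)-G$ belongs to $\D$, has Laplacian $\sigma-\mu$, and satisfies
$$\langle\chi,\chi\rangle=\log(1/r)+2\int G\,d\sigma\ll\log(1/r).$$
By the submean inequality and the Cauchy--Schwarz inequality,
\begin{align*}
\log|q(y_0)|\le\int U\,d\sigma&=m(P)+d\cdot\int G\,d\sigma-\langle u,\chi\rangle\\
&\le m(P)+\delta\sqrt r+O\bigl(\sqrt{A(P)\log(1/r)}\bigr).
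\end{align*}
We take $r$ to be a small constant multiple of $\delta^{-4}$ and apply Lemma~\ref{Tip} to $q$.
\end{proof}

\begin{prop}
\label{NotMonic}
If $P\in\Qb[x,y]$ is not monic, then $h(P)\gg\delta^{-3}(\log2\delta)^{-1}$.
\end{prop}

\begin{proof}
Exchanging the variables if necessary, we may assume that $l\ge1$.  Define $A_v$ like $A(P)$, with $m_v$ in place of $m$.  The resultant is an integer polynomial, homogeneous of degree $d$ in the coefficients of $q$ and of degree $l$ in those of $P$.  For finite $v$, we therefore have $m_v(R)\le(d+l)m_v(P)$.  As $m_v(p)\le m_v(P)$, this gives $A_v\ge0$.  Hence $A_v$ and $m_v(P)-\log|a|_v$ are non-negative at all places, and
\begin{gather*}
\sum_vn_vA_v=2d\,h(P)-(d-l)h(p)-h(R)\le2\delta h(P),\\
\sum_vn_v\bigl(m_v(P)-\log|a|_v\bigr)=h(P).
\end{gather*}
Averaging Lemma~\ref{Energy} over the archimedean places, we obtain
$$h(P)+\sqrt{\delta h(P)\log2\delta}\gg1/\delta,$$
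which implies the stated bound.
\end{proof}

\section{Monic Polynomials of Small Height}

Let $P\in\C[x,y]$ be monic.  As in the proof of Kronecker's theorem for polynomials in several variables (cf.\ \cite{Boyd}), we start from the Newton polygon.  For $x\to\infty$, the $d$ roots of $P(x,\cdot)$ all tend to infinity, so their Puiseux expansions have leading terms $b_jx^{\alpha_j}$ with
$$\alpha_1\ge\cdots\ge\alpha_d>0.$$
Among equal \emph{slopes} $\alpha_j$, we order the terms so that $|b_j|$ is non-increasing.  We call $j$ a \emph{corner} if $j=0$, $j=d$, or $\alpha_j>\alpha_{j+1}$.  For a corner $j$, the sum $\alpha_1+\cdots+\alpha_j$ is an integer, and the coefficient of $x^{\alpha_1+\cdots+\alpha_j}y^{d-j}$ in $P$ is
$$a_j=\pm p\,b_1\cdots b_j.$$
The slopes depend only on which monomials occur in $P$, and their sum is $\deg_xP$.  Each is a quotient of two integers in $[1,\delta]$, so distinct slopes differ by at least $\delta^{-2}$.

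\begin{defn}
The \emph{defect} $\ve(P)$ is the maximum of $m(P)-\log|a_j|$ over all corners $j$.
\end{defn}

For each $x\in\C$, we number the roots $y_j(x)$ of $P(x,\cdot)$ so that $G(y_1)\ge\cdots\ge G(y_d)$.  On $\C\setminus\M$ we use the coordinate $\tau=s+i\theta$ given by $x=\Psi(e^\tau)$.  Thus $s=G(x)$, and $\theta$ is taken modulo $2\pi$.  We set
$$\gamma_j=G(y_j)-\alpha_js.$$

\begin{lem}
\label{Slopes}
For every corner $j$, we have $\log|a_j|\le m(P)$.  For $1\le j\le d$, the mean of $|\gamma_j|$ on any circle $s=\mathrm{const}$ is $O(\ve(P))$, and for all $n\ge1$,
$$\iint_{1/n<s<2/n}|\nabla\gamma_j|\,ds\,d\theta\ll\ve(P).$$
\end{lem}

\begin{proof}
The function $G(y_1)+\cdots+G(y_j)$ is continuous on $\C$.  Away from the zeros of the discriminant, it is locally a maximum of subharmonic functions, so it is subharmonic everywhere.  Thus $\phi_j=\gamma_1+\cdots+\gamma_j$ is subharmonic on the complement of $\M$ in the sphere, with
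$$\phi_j(\infty)=\log|b_1\cdots b_j|.$$
The means of $\phi_j$ and of $\max(\phi_j,0)$ on circles increase as $s$ decreases.  Letting $s\to0$, we see that both are at most
$$\int\sum_{i=1}^dG(y_i(x))\,d\mu(x)=m(P)-\log|p|\le\ve(P).$$
The mean of $\phi_j$ is at least $\phi_j(\infty)$.  For a corner $j$, we have $\phi_j(\infty)=\log|a_j/p|$, which gives the first claim and shows that $\phi_j(\infty)\ge-\ve(P)$.  Between consecutive corners, $\phi_j(\infty)$ is concave in $j$, so this lower bound holds for all $j$.  The mean of $|\phi_j|$ is therefore at most $3\ve(P)$.

A subharmonic function $\phi$ on a disk $D_{2r}$ of radius $2r$ satisfies
$$\iint_{D_r}|\nabla\phi|\ll r^{-1}\iint_{D_{2r}}|\phi|,$$
where $D_r$ is concentric.  Indeed, for $r=1$ the mass of $\Delta\phi$ in $D_{3/2}$ is $O(\iint|\phi|)$, and on $D_{3/2}$ the function $\phi$ is the potential of this mass plus a harmonic function.  Covering the cylinder by disks of radius $1/(4n)$ with bounded overlap, we get the gradient bound for $\phi_j$.  Finally, $\gamma_j=\phi_j-\phi_{j-1}$.
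\end{proof}

We write $P^*(x)=P(x,x)$.  This is non-zero unless $P$ is a multiple of $x-y$.

\begin{prop}
\label{Diagonal}
There is a constant $c_0>0$ with the following property.  If $P\in\C[x,y]$ is monic, $P^*\neq0$, $\deg_xP\ge d$, and
$$\ve(P)\le c_0\delta^{-7}(\log2\delta)^{-2},$$
then $\deg_xP=d$ and $m(P^*)\le m(P)-d$.
\end{prop}

\begin{proof}
Let $\eta>0$ be a sufficiently small absolute constant; implied constants without subscripts do not depend on it.  By Proposition~\ref{Consecutive}, we can choose $n\ge3$ such that
$$|\lambda_n|,|\lambda_{n+1}|\ge\frac15,\qquad\frac{\delta^2\log n}n\le\eta^2,\qquad n\ll_\eta\delta^2\log2\delta.$$
We take $c_0$ so small that $\ve(P)\le\eta n^{-2}\delta^{-3}$, and we write
$$\omega=\frac\eta{n\delta^2}.$$

Consider $\rho=dy/dx=-P_x/P_y$, a non-zero meromorphic function on the compact Riemann surface of the curve $P=0$.  By B\'ezout's theorem, its degree is $O(\delta^2)$.  Let $L$ be a large absolute multiple of $\log n$, and let
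$$Z=\max\bigl(-L,\min(L,\log|\rho|)\bigr).$$
This is a Lipschitz function on the surface, with Dirichlet integral $4\pi L\deg\rho\ll\delta^2\log n$.  By conformal invariance of the Dirichlet integral and Lemma~\ref{Slopes}, there is a set of $s\in(1/n,2/n)$ of positive measure for which
\begin{equation}
\label{GoodCircle}
\sum_{j=1}^d\int_0^{2\pi}|\nabla\gamma_j|\,d\theta\ll\omega,\qquad\sum_{\text{sheets}}\int_0^{2\pi}\Bigl|\frac{\partial Z}{\partial\theta}\Bigr|^2d\theta\ll n\delta^2\log n.
\end{equation}
For almost every $s$, the circle avoids the zeros of the discriminant, and the $\gamma_j$ are absolutely continuous on it.  Also, two functions with locally integrable gradients have the same gradient almost everywhere on the set where they agree.  So for almost every $s$ and $\theta$, any local holomorphic branch $y$ with $G(y)=G(y_j)$ satisfies $\nabla G(y)=\nabla G(y_j)$.  We fix $s$ with all these properties.

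By \eqref{GoodCircle} and Lemma~\ref{Slopes}, $\gamma_j\ll\omega$ on the whole circle, so $|\gamma_j|<s/(3\delta^2)$.  The inverse image of the circle in the curve is a disjoint union of loops.  Each is given by a branch $y(\theta)$ of least period $2\pi r$, and the integers $r$ sum to $d$.  The intervals of radius $s/(3\delta^2)$ around the distinct numbers $\alpha_js$ are disjoint and do not contain $0$.  Hence $y(\theta)\notin\M$, and each loop has a single slope $\alpha$ with $G(y)=\alpha s+O(\omega)$.  Every $\alpha_j$ is the slope of some loop.

Fix a loop, and write $y=\Psi(e^{\tau'})$, so that $\tau'$ is locally a holomorphic function of $\tau$.  The gradient of $\re(\tau'-\alpha\tau)$ has length $|d\tau'/d\tau-\alpha|$, so \eqref{GoodCircle} gives
\begin{equation}
\label{Derivative}
\int_0^{2\pi r}\Bigl|\frac{d\tau'}{d\tau}-\alpha\Bigr|\,d\theta\ll\omega.
\end{equation}
There is therefore a real number $\beta$ such that
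\begin{equation}
\label{Affine}
\tau'=\alpha\tau+i\beta+O(\omega)\qquad(0\le\theta\le2\pi r).
\end{equation}
Around the loop, $\tau'$ changes by an element of $2\pi i\Z$.  As $\alpha r$ has denominator at most $\delta$, it follows that $\alpha r\in\Z$.

By the chain rule,
$$\log|\rho|=\re\bigl(\Lambda(e^{\tau'})-\Lambda(e^\tau)+\tau'-\tau\bigr)+\log|d\tau'/d\tau|.$$
We compare this with the $2\pi r$-periodic function
$$H(\theta)=\re\bigl(\Lambda(e^{\alpha\tau+i\beta})-\Lambda(e^\tau)\bigr)+(\alpha-1)s+\log\alpha.$$
Since $1/(n\delta)\le\alpha s\le1$, Lemma~\ref{Univalent}(i) shows that $H\ll\log n$, and we may suppose that $L$ was chosen with $|H|\le L$.  The same lemma and \eqref{Affine} give
$$\log|\rho|=H+O(n\delta\omega)+\log|1+Y|,\qquad Y=\alpha^{-1}\frac{d\tau'}{d\tau}-1.$$
Thus $|Z-H|\ll\eta+\min(L,|\log|1+Y||)\ll\eta+L|Y|$.  By \eqref{Derivative}, the mean of $|Z-H|$ over the loop is $O(\eta)$.

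Let $k\in\{n,n+1\}$.  By integration by parts and \eqref{GoodCircle}, the mean of $Ze^{ik\theta}$ over the loop is $O(k^{-1}\sqrt{n\delta^2\log n})=O(\eta)$.  The mean of $He^{ik\theta}$ is
$$\tfrac12e^{-ks}\bigl(e^{-i\beta k/\alpha}\lambda_{k/\alpha}-\lambda_k\bigr).$$
As $ks\le3$, we conclude that
\begin{equation}
\label{Match}
e^{-i\beta k/\alpha}\lambda_{k/\alpha}=\lambda_k+O(\eta)\qquad(k=n,\,n+1).
\end{equation}
The right hand side is non-zero, so $n/\alpha$ and $(n+1)/\alpha$ are integers.  Hence $1/\alpha$ is an integer, and $\alpha\le1$.  This holds for every loop.  As the $d$ slopes have sum $\deg_xP\ge d$, they all equal $1$, and $\deg_xP=d$.

Now \eqref{Match} says that $e^{in\beta}$ and $e^{i(n+1)\beta}$ are both $1+O(\eta)$, so $e^{i\beta}=1+O(\eta)$.  For every integer $k$, we therefore have $|e^{ik\beta}-1|^2\ll|k|\eta$.  By Lemma~\ref{Univalent}(ii), the mean square of $\Psi(e^{\tau+i\beta})-\Psi(e^\tau)$ is $O(\eta)$.  By \eqref{Affine} and Lemma~\ref{Univalent}(i), $y=\Psi(e^{\tau+i\beta})+O(n\omega)$.  The mean of $|y-x|^2$ over each loop is thus $O(\eta)$, and the mean of $\log|y-x|$ is at most $-1$.  Since $P^*(x)=p\prod_j(x-y_j(x))$, the mean of $\log|P^*|$ over our circle is at most $\log|p|-d\le m(P)-d$.  This mean is at least $m(P^*)$, because the mean of $\log|x-c|$ is $\max(G(c),s)$.
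\end{proof}

\begin{thm}
\label{Gap}
Let $P\in\Qb[x,y]$ be irreducible, of degree at most $\delta$ in each variable.  If the curve $P=0$ is not special, then
$$h(P)\gg\delta^{-8}(\log2\delta)^{-2}.$$
\end{thm}

\begin{proof}
By Proposition~\ref{NotMonic} and symmetry, we may assume that $P$ is monic and $\deg_xP\ge d$.  Suppose that $h(P)\le c_1\delta^{-8}(\log2\delta)^{-2}$, where $c_1>0$ is small.  For each corner $j$, the numbers $m_v(P)-\log|a_j|_v$ are non-negative by Lemma~\ref{Slopes}, and their sum with weights $n_v$ is $h(P)$.  The mean of $\ve(\sigma P)$ over the complex embeddings $\sigma$ is therefore at most $(\delta+1)h(P)$.  So Proposition~\ref{Diagonal} applies to $\sigma P$ for all but a proportion $t\le2c_1/c_0$ of the embeddings.  In particular, $\deg_xP=d$.

For the other embeddings, $m(\sigma P^*)\le m(\sigma P)+O(d)$ by \eqref{Length}.  At the finite places, $m_v(P^*)\le m_v(P)$.  Summing over all places,
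$$0\le h(P^*)\le h(P)-(1-t)d+O(td).$$
This is impossible if $c_1$ is small enough.
\end{proof}

\section{Small Points on Curves}

If $i\ge0$ has binary expansion $\sum_j\epsilon_j2^j$, let $E_i=\prod_j\xi_j^{\epsilon_j}$.  This is a monic integer polynomial of degree $i$.  For $D=2^k$, let $\V_D$ denote the space of polynomials in $x$ and $y$ of degree less than $D$ in each variable, with basis $E_i(x)E_j(y)$, $0\le i,j<D$.  By Lemma~\ref{Green},
\begin{equation}
\label{Basis}
|E_i(c)|\le De^{DG(c)}\qquad(i<D).
\end{equation}

\begin{lem}
\label{Shift}
If $|\zeta|=1$, multiplication by $x$ on $\C[x]/(\xi_k-\zeta)$ has norm at most $k+1$ for the $\ell^1$ norm in the basis $E_0,\ldots,E_{D-1}$.
\end{lem}

\begin{proof}
From $\xi_l^2=\xi_{l+1}-\xi_0$, we get by induction
$$x\,\xi_0\xi_1\cdots\xi_{l-1}=\xi_l-\sum_{j=1}^l\xi_0\prod_{j\le t<l}\xi_t.$$
So if the binary expansion of $i$ ends in exactly $l$ ones, then $xE_i$ is $E_{i+1}$ minus $l$ basis elements.  Here $l\le k$, and $E_D=\zeta E_0$ in the quotient.
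\end{proof}

The next proposition is an explicit form of one of Zhang's inequalities \cite{Zhang}.

\begin{prop}
\label{Count}
Let $P\in\Qb[x,y]$ be irreducible, of degree at most $\delta$ in each variable, and let $D=2^k\ge4\delta$.  If $P$ has at least $2\delta D$ zeros $(a,b)\in\Qb^2$ with $\hat h(a)+\hat h(b)\le t$, then
$$h(P)\ll\delta t+\frac{\delta^2\log D}D.$$
\end{prop}

\begin{proof}
The multiples of $P$ in $\V_D$ form a subspace of codimension $r\le2\delta D$.  Let $\mathbf A$ be the matrix whose columns are the coordinates of the $D^2-r$ polynomials $P\,E_i(x)E_j(y)$ which lie in $\V_D$.  By B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$, an element of $\V_D$ vanishing at all of the given zeros is a multiple of $P$.  We can therefore select $r$ of them whose evaluation functionals form a basis for the annihilator of this subspace.  Let $\mathbf B$ be the $r\times D^2$ matrix of these functionals.

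We work over a number field containing all entries.  Let $H_v$ denote the norm of the vector of maximal minors of a matrix, using the Euclidean norm at archimedean $v$ and the maximum norm at finite $v$.  The maximal minors of $\mathbf A$ are proportional, up to sign, to the complementary minors of $\mathbf B$ (see \cite[\S2.8]{BG}), so
$$\sum_vn_v\log H_v(\mathbf A)=\sum_vn_v\log H_v(\mathbf B).$$
By \eqref{Basis} and Hadamard's inequality at the archimedean places, and the ultrametric inequality elsewhere, the right hand side is at most $r(3\log D+Dt)$.

For finite $v$, Gauss's lemma gives $\log H_v(\mathbf A)=(D^2-r)m_v(P)$.  For archimedean $v$, we regard $P$ as a complex polynomial.  For $|\zeta|=|\zeta'|=1$, we identify $\V_D$ with
$$\C[x,y]/(\xi_k(x)-\zeta,\ \xi_k(y)-\zeta').$$
The matrix of multiplication by $P$ on this algebra consists of the columns of $\mathbf A$ and $r$ further columns, which have norm at most $(k+1)^{2\delta}\|P\|$ by Lemma~\ref{Shift}.  Its determinant is the product of the values of $P$ at the $D^2$ points $(x,y)$ with $\xi_k(x)=\zeta$ and $\xi_k(y)=\zeta'$, counted with multiplicity.  By \eqref{Length},
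$$\sum_{\xi_k(x)=\zeta}\ \sum_{\xi_k(y)=\zeta'}\log|P(x,y)|\le\log H_v(\mathbf A)+r\,m(P)+O(r\delta\log D).$$
The mean of the left hand side over $\zeta$ and $\zeta'$ is $D^2\iint\log|P|\,d\mu_k\,d\mu_k$, where $\mu_k$ is the probability measure with potential $D^{-1}\log^+|\xi_k|$.  By Lemma~\ref{Green}, this potential is $G+O(1/D)$.  Replacing $\mu_k$ by $\mu$ one variable at a time, we see that the mean is $D^2m(P)+O(\delta D)$.  Hence
$$\log H_v(\mathbf A)\ge(D^2-r)m_v(P)-O(\delta^2D\log D).$$
Summing over $v$, we get $(D^2-r)h(P)\ll\delta D^2t+\delta^2D\log D$.  Finally, $D^2-r\ge D^2/2$.
\end{proof}

Since $\hat h$ vanishes on $\PCF$, the following result contains Theorem~\ref{main}.

\begin{thm}
\label{bogomolov}
There is a constant $c_2>0$ such that every irreducible, non-special curve of degree $\delta$ in $\C^2$ has $O(\delta^{12})$ points $(a,b)\in\Qb^2$ with
$$\hat h(a)+\hat h(b)\le c_2\delta^{-10}.$$
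\end{thm}

\begin{proof}
If the curve is not defined over $\Qb$, some automorphism of $\C$ over $\Qb$ carries it to a different curve with the same algebraic points, so it has at most $\delta^2$ of them.  Otherwise, let $D$ be the least power of $2$ exceeding $\delta^{11}/c_2$.  If there are at least $2\delta D$ such points, Theorem~\ref{Gap} and Proposition~\ref{Count} give
$$\delta^{-8}(\log2\delta)^{-2}\ll c_2\delta^{-9}\log(\delta/c_2).$$
For $c_2$ small enough, this is false for every $\delta\ge1$.
\end{proof}

\section{Galois Orbits of Pairs}

For probability measures $\nu$ and $\nu'$ on a compact subset of $\C$ or $\C^2$, let
$$W(\nu,\nu')=\sup_\psi\Bigl|\int\psi\,d\nu-\int\psi\,d\nu'\Bigr|,$$
where $\psi$ ranges over the real functions with Lipschitz constant at most $1$.  We identify a finite set with the uniform probability measure on it.  Throughout this section, $D=2^k\ge2$.  For a set $S\subset\C^2$ of $D^2$ points, $\Van(S)$ denotes the determinant, defined up to sign, of the values on $S$ of our basis of $\V_D$.

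Sets with nearly maximal determinant are known to be equidistributed in great generality (see, e.g., \cite{DMN}).  For the estimate we need, we use a variance bound of a kind familiar from orthogonal polynomial ensembles (cf.\ \cite{BrD}).

\begin{lem}
\label{Variance}
If $S,S'\subset\M\times\M$ are sets of $D^2$ points with non-zero determinants, then
$$W(S,S')^2\le64D^{-3}\bigl(D^2\log(2D^6)-\log|\Van(S)\Van(S')|\bigr).$$
\end{lem}

\begin{proof}
Let $\Omega=S\cup S'$, let $\psi$ be as above, and write $\psi(Y)$ for the sum of $\psi$ over a set $Y$.  For real $t$, let
$$\Theta(t)=\log\sum_{Y\subseteq\Omega,\ |Y|=D^2}|\Van(Y)|^2e^{t\psi(Y)}.$$
By the Cauchy--Binet formula, $e^{\Theta(t)}$ is the Gram determinant of the functions $e^{t\psi/2}E_i(x)E_j(y)$ in $\ell^2(\Omega)$.  Hadamard's inequality and \eqref{Basis} give $\Theta(0)\le D^2\log(2D^6)$.

Let $\Pi$ be the orthogonal projection onto the span of these functions.  We regard functions on $\Omega$ as multiplication operators and use the Hilbert--Schmidt norm.  Differentiating the Gram determinant twice, we find
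$$\Theta''(t)=\tr(\Pi\psi^2)-\tr(\Pi\psi\Pi\psi)=\tfrac12\|[\Pi,\psi]\|^2\le\tfrac12\|[\Pi,x]\|^2+\tfrac12\|[\Pi,y]\|^2,$$
where the inequality follows entry by entry from the Lipschitz condition.  Since $x$ is a normal operator, $\|x\Pi\|=\|\Pi x\|$, and so $\frac12\|[\Pi,x]\|^2=\|(1-\Pi)x\Pi\|^2$.  Multiplication by $x$ maps a subspace of codimension $D$ in $\V_D$ into $\V_D$.  Thus $(1-\Pi)x\Pi$ has rank at most $D$ and operator norm at most $2$.  The same holds for $y$, so $\Theta''\le8D$.  Consequently,
$$2\log|\Van(S)\Van(S')|+t\bigl(\psi(S)-\psi(S')\bigr)\le\Theta(t)+\Theta(-t)\le2\Theta(0)+8Dt^2.$$
We take $t=(\psi(S)-\psi(S'))/(16D)$.
\end{proof}

The monic polynomial $\xi_k$ has derivative congruent to $1$ modulo $2$, so its discriminant is a non-zero integer.  Its set of roots $R_k$ therefore has $D$ elements, and $|\Van(R_k\times R_k)|\ge1$.  The next lemma is a case of the results of \cite{FRL}; we recall the argument.

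\begin{lem}
\label{Centers}
We have $W(R_k,\mu)^2\ll(\log D)/D$.
\end{lem}

\begin{proof}
Let $\nu$ be the average of the uniform measures on the circles of radius $r=D^{-2}$ around the points of $R_k$, so that $W(R_k,\nu)\le r$.  By the submean inequality and the bound on the discriminant, $\iint\log|c-c'|\,d\nu\,d\nu\ge(\log r)/D$.  By Lemma~\ref{Univalent}(iii), the potential $u\in\D$ of $\nu-\mu$ therefore satisfies
$$\langle u,u\rangle\le\frac{\log(1/r)}D+2\sqrt r\ll\frac{\log D}D.$$
In estimating $W(\nu,\mu)$, we may take $\psi$ to be smooth, with $\psi(0)=0$, and cut it off between $|c|=3$ and $|c|=4$.  Then $\langle\psi,\psi\rangle\ll1$, and we apply the Cauchy--Schwarz inequality to $\langle\psi,u\rangle$.
\end{proof}

\begin{thm}
\label{equi}
Let $F$ be a number field, and let $a,b\in\PCF$ be distinct, each of degree at least $N$ over $F$.  For an embedding $\sigma\colon F\to\C$, let $O_\sigma$ be the set of images of $(a,b)$ under the extensions of $\sigma$ to $F(a,b)$.  Then
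$$\frac1{[F:\Q]}\sum_\sigma W(O_\sigma,\mu\times\mu)\ll N^{-1/25}.$$
\end{thm}

\begin{proof}
We may assume that $N$ is large.  Let $O$ be the set of conjugates of $(a,b)$ over $F$, so that $|O|\ge N$.  Suppose that a non-zero element of $\V_D$ vanishes on $O$.  Its zero locus has degree less than $2D$.  The diagonal does not meet $O$, and a horizontal or vertical line contains at most $|O|/N$ of its points.  Applying Theorem~\ref{main} to the other components, we get
$$|O|\le2D|O|/N+C(2D)^{12}.$$
We can therefore choose $D\gg N^{1/12}$ so that there is no such element.  Then some $S\subseteq O$ has $\Van(S)\neq0$.

Let $K$ be a finite Galois extension of $\Q$ containing $F(a,b)$.  As $\Van(S)$ is a non-zero algebraic integer, the mean of $\log|\Van(\gamma S)|$ over $\gamma\in\Gal(K/\Q)$ is non-negative.  By Lemma~\ref{Variance}, the mean of $W(\gamma S,R_k\times R_k)^2$ is $O((\log D)/D)$.  Since $W(R_k\times R_k,\mu\times\mu)\le2W(R_k,\mu)$, Lemma~\ref{Centers} shows that the mean of $W(\gamma S,\mu\times\mu)$ is $O(N^{-1/25})$.  The uniform measure on $O_\sigma$ is the average of the uniform measures on the sets $\gamma S$ with $\gamma|_F=\sigma$, and $W$ is convex in each argument.
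\end{proof}

\section{Some Consequences}

We first prove Theorem~\ref{mult}, over an arbitrary number field and together with its additive counterpart.

\begin{prop}
\label{Relations}
Let $F$ be a number field, let $c_1,\ldots,c_n$ be distinct non-zero elements of $\PCF$, and let $k_1,\ldots,k_n$ be non-zero integers.  If $\prod c_i^{k_i}\in F$ or $\sum k_ic_i\in F$, then
$$\min_i\,[F(c_i):F]\le Cn^{25}\qquad\text{and}\qquad[F(c_1,\ldots,c_n):F]\le C^n(n!)^{25},$$
where $C$ is an absolute constant.
\end{prop}

\begin{proof}
If $0<|c|<\frac14$, then $f_c$ has an attracting fixed point with non-zero multiplier, so the orbit of $0$ is infinite (see \cite[Ch.~III]{CG}).  Thus all conjugates of the $c_i$ have absolute value at least $\frac14$.  Let $\phi(c)=\log\max(|c|,\frac14)$ in the multiplicative case and $\phi(c)=\re c$ in the additive case.  This is a Lipschitz function.  It takes different values at the points $-2$ and $\frac14$ of $\partial\M$, so its variance $v$ with respect to $\mu$ is positive.

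Let $N=\min_i[F(c_i):F]$; we may assume that $N\ge2$.  Given $\sigma\colon F\to\C$, choose an extension $\gamma$ of $\sigma$ to $F(c_1,\ldots,c_n)$ uniformly at random.  Let $\Gamma_{ij}$ be the covariance of $\phi(\gamma c_i)$ and $\phi(\gamma c_j)$, averaged over $\sigma$.  For $i\neq j$, Theorem~\ref{equi} gives $\Gamma_{ij}\ll N^{-1/25}$.  Applied to $c_i$ and one of its other conjugates over $F$, it gives $\Gamma_{ii}=v+O(N^{-1/25})$.  By hypothesis, $\sum k_i\phi(\gamma c_i)$ depends only on $\sigma$, so
$$0=\sum_{i,j}k_ik_j\Gamma_{ij}\ge\bigl(v-O(nN^{-1/25})\bigr)\sum_ik_i^2.$$
Thus $N\le Cn^{25}$.  If we adjoin to $F$ some $c_i$ of degree $N$, the other $n-1$ parameters satisfy the hypothesis over the new field.  The second bound follows by induction.
\end{proof}

There are only finitely many algebraic integers of bounded degree whose conjugates all lie in the disk $|c|\le2$.  This completes the proof of Theorem~\ref{mult}, and the case $n=1$ gives the following:

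\begin{cor}
A subgroup of $\Qb^\times$ of finite rank contains only finitely many elements of $\PCF$.
\end{cor}

\begin{proof}
There is a number field $F$ which contains a positive power of each element of the subgroup.
\end{proof}

Next we consider real curves.  The following statement gives a polynomial form of another uniform bound of \cite{DM}.

\begin{cor}
If $Q\in\R[X,Y]$ has degree $\delta\ge1$, there are $O(\delta^{12})$ non-real $c\in\PCF$ with $Q(\re c,\operatorname{Im}c)=0$.
\end{cor}

\begin{proof}
The points $(c,\bar c)\in\PCF\times\PCF$ lie on the curve $Q(\frac{x+y}2,\frac{x-y}{2i})=0$.  None of them lies on the diagonal, and at most one lies on any horizontal or vertical line.  We apply Theorem~\ref{main} to the other components.
\end{proof}

We do not know the true order of magnitude in Theorem~\ref{main} or in Theorem~\ref{Gap}.

\begin{que}
Does an irreducible, non-special curve of degree $\delta$ contain only $O(\delta^2)$ points of $\PCF\times\PCF$?
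\end{que}

\begin{que}
Is $h(P)$ bounded below by a positive absolute constant, as $P$ ranges over the irreducible polynomials in $\Qb[x,y]$ which define non-special curves?
\end{que}

\end{document}
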